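\documentclass[11pt,leqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\db}{\bar\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}

\title{K\"ahler groups acting on piecewise hyperbolic complexes}
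\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Siu--Sampson formula for harmonic maps into piecewise Euclidean $\CAT(0)$ and piecewise hyperbolic $\CAT(-1)$ complexes with finitely many shapes, in every dimension and with no further condition on the links. It follows that every non-elementary action of a K\"ahler group on a piecewise hyperbolic $\CAT(-1)$ complex comes from a fibration over a curve. The infinite K\"ahler groups that act geometrically on such a complex are therefore extensions of cocompact Fuchsian groups by finite groups.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Serre's problem}
A \emph{K\"ahler} (resp.\ \emph{projective}) \emph{group} is the fundamental group of a compact K\"ahler (resp.\ projective) manifold. Serre's problem asks which finitely presented groups arise in this way; see \cite{ABCKT,Py}. Complete answers are known only within particular classes of groups. The class considered here consists of the symmetry groups of negatively curved polyhedra.

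The strongest restrictions come from harmonic maps. Siu \cite{Siu} and Sampson \cite{Sam} found an integration by parts which shows that harmonic maps from compact K\"ahler manifolds to suitable targets are pluriharmonic. For real hyperbolic targets it also bounds the rank by two. Carlson and Toledo \cite{CT} deduced that maps to closed real hyperbolic manifolds factor, up to homotopy, through a circle or a Riemann surface.

Gromov and Schoen \cite{GS} constructed harmonic maps into general nonpositively curved complexes. They justified the integration by parts for \emph{F-connected} complexes, in which any two adjacent cells lie in a common flat. This covers trees and Euclidean buildings. Daskalopoulos and Mese \cite{DM} extended the regularity theory to complexes in which adjacent cells lie in a common totally geodesic manifold, with applications to hyperbolic buildings \cite{DMV}. Breiner, Dees and Mese \cite{BDM} treated Euclidean buildings that are not locally compact. Most polyhedra satisfy no condition of this kind, and the validity of the Siu--Sampson formula for them has remained open.

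\subsection{Polyhedral complexes}
We fix the class of targets first.

\begin{definition}
Let $\kappa\in\{0,-1\}$. A \emph{$\kappa$-complex} is a connected simplicial complex $K$ built from geodesic simplices of constant curvature $\kappa$, glued by isometries, such that only finitely many isometry types of simplices occur and the path metric is $\CAT(\kappa)$. Groups act on $K$ by simplicial isometries. An action is \emph{non-elementary} if it has no finite orbit in $K\cup\partial K$. A group is \emph{polyhedrally $\CAT(-1)$} if it acts properly and cocompactly on a $(-1)$-complex.
\end{definition}

A $\kappa$-complex is complete and finite dimensional \cite[I.7]{BH}, but it need not be locally finite. Complexes of convex polytopes are included after subdivision.

\begin{example}\label{ex}
Cocompact real hyperbolic lattices, word hyperbolic Coxeter groups and the groups obtained by strict hyperbolization \cite{CD} are polyhedrally $\CAT(-1)$. So are the fundamental groups of negatively curved triangles of finite groups \cite[II.12]{BH}. The last family contains many infinite groups with property (T) whose complexes are not buildings \cite{CCKW}.
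\end{example}

\subsection{Main results}
By a \emph{fibration} we mean a surjective holomorphic map $\varphi\colon X\to C$ onto a compact Riemann surface, with connected fibers. Its multiple fibers make $C$ an orbifold, and $\varphi$ induces a surjection $\varphi_*\colon\pi_1(X)\to\pi_1^{\orb}(C)$. For complexes of dimension one, the following is known.

\begin{theorem}[{\cite[Section 9]{GS}, see also \cite{Py}}]
Let $X$ be a compact K\"ahler manifold. If $\pi_1(X)$ acts non-elementarily on a simplicial tree, then $X$ has a fibration $\varphi$ over a hyperbolic orbifold such that $\ker\varphi_*$ acts trivially on the minimal subtree.
\end{theorem}

We extend this to all dimensions.

\begin{theorem}\label{thm:main}
Let $X$ be a compact K\"ahler manifold, and let $G=\pi_1(X)$ act non-elementarily on a $(-1)$-complex $K$. Then there is a fibration $\varphi\colon X\to C$ over a hyperbolic orbifold such that $\ker\varphi_*$ acts trivially on a nonempty closed convex $G$-invariant subset of $K$.
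\end{theorem}

This settles Serre's problem for polyhedrally $\CAT(-1)$ groups.

\begin{theorem}\label{thm:class}
For a polyhedrally $\CAT(-1)$ group $G$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $G$ is K\"ahler;
\item $G$ is projective;
\item $G$ is finite, or the quotient of $G$ by some finite normal subgroup is a cocompact Fuchsian group.
\end{enumerate}
\end{theorem}

In particular, none of the infinite Kazhdan groups in Example \ref{ex} is K\"ahler. Read in the other direction, the theorem obstructs polyhedral metrics.

\begin{corollary}\label{cor:metric}
A compact aspherical K\"ahler manifold of complex dimension at least two is not homotopy equivalent to a finite piecewise hyperbolic complex that is locally $\CAT(-1)$.
\end{corollary}

Thus a closed complex hyperbolic manifold of complex dimension at least two has no such polyhedral model, of any dimension, although its sectional curvature is negative. The corresponding question for piecewise Euclidean metrics was studied in \cite{CDM} for real hyperbolic manifolds and in \cite{DOZ} for certain locally symmetric spaces of higher rank.

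\subsection{Outline of the proof and comparison with earlier work}
Let $f$ be an equivariant harmonic map to $K$, and let $\pi$ be the pull-back of the metric. There are three steps.
\begin{enumerate}
\item[Step 1.] Comparing $f$ with its translates, we show that $\pi\in W^{1,2}$ and that the second derivatives of $f$ are square integrable.
\item[Step 2.] We show that the Gauss equation, which expresses certain second derivatives of $\pi$ through the Hessian of $f$, holds in the sense of distributions.
\item[Step 3.] We deduce the Siu--Sampson theorem for $\kappa=0$ and $\kappa=-1$ (Theorem \ref{thm:SS}). For $\kappa=-1$ we then construct the fibration.
\end{enumerate}

The new idea is in Step 2. The arguments in \cite{GS,DM} rest on the fact that the singular set of $f$ has codimension two. This fails for general complexes: already between cone surfaces, a harmonic map can collapse an arc to a vertex \cite{Kuw}. We do not estimate the singular set. Instead we show that, on the preimage of an open simplex, the normal component of $df$ has rank at most one outside a set of capacity zero. A matrix of rank one is determined up to isometry by its Gram matrix, and this lets us integrate by parts in terms of $\pi$. The error is controlled by the second singular value, which also serves as the cut-off function.

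Step 1 adapts the comparison used by Korevaar and Schoen \cite{KS1} to prove Lipschitz continuity. The pointwise computation in Step 3 is that of Siu and Sampson, and the passage to a double cover follows the treatment of trees in \cite{GS}.

Some cases of Theorem \ref{thm:class} were known by other methods. These include small cancellation groups \cite{DG}, Coxeter groups \cite{PyC} and cubulated groups \cite{DP}. Those methods use subgroups of codimension one, which groups with property (T) do not have.

\subsection{Organization}
Section \ref{pre} sets up calculus for maps into a complex and collects the facts we need about Sobolev functions and fibrations. Section \ref{pf} carries out the three steps and then proves Theorem \ref{thm:class} and Corollary \ref{cor:metric}.

\section{Preliminaries}\label{pre}

\subsection{Linear coordinates on a complex}
Let $K$ be a $\kappa$-complex. For a simplex $c$, write $c^\circ$ for its relative interior and $\St(c)$ for its open star. The set $c^\circ$ is convex in $K$, and the induced metric is its own metric of constant curvature. This follows from the description of small balls as cones over links \cite[I.7]{BH}, since local geodesics in $K$ are geodesics.

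Let $k=\dim c$. If $\kappa=0$, let $V_c$ be the Euclidean affine $k$-space spanned by $c$. If $\kappa=-1$, let $V_c$ be the Minkowski space $\R^{k,1}$, with $c$ placed in the hyperboloid $\la x,x\ra=-1$. When $c$ is a face of $d$, we have $V_c\subset V_d$, and the orthogonal complement is positive definite. The orthogonal projections $V_d\to V_c$ fit together to give a map
\[
y_c\colon\St(c)\longrightarrow V_c .
\]
Let $\rho_c(x)$ be the length of $x-y_c(x)$. Both $y_c$ and $\rho_c$ are locally Lipschitz, and $\rho_c$ vanishes exactly on $c^\circ$. For $\kappa=-1$ we have $\rho_c^2=-1-\la y_c,y_c\ra$. In estimates we use auxiliary Euclidean norms on the Minkowski spaces. As there are finitely many shapes, all constants can be taken independent of the simplices.

Let $(M,g)$ be a closed Riemannian manifold of dimension $m\geq3$, and let $\pi_1(M)$ act on $K$. For an equivariant Lipschitz map $f\colon\widetilde M\to K$, put
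\[
A_c=f^{-1}(c^\circ),\qquad U_c=f^{-1}(\St(c)),\qquad y^c=y_c\circ f\colon U_c\to V_c .
\]
The sets $A_c$ partition $\widetilde M$. The open set $U_c$ meets no other $A_{c'}$ with $\dim c'=\dim c$, so only countably many $A_c$ are nonempty.

Almost every $x\in A_c$ is a density point of $A_c$ at which $y^c$ is differentiable. There we put $df=dy^c$. A point at distance $r$ from $x$ lies within $o(r)$ of $A_c$, so $|df(v)|$ is the metric derivative of $f$ in the direction $v$. Hence
\[
\pi=\la df,df\ra,\qquad e=\tr_g\pi,\qquad E(f)=\int_Me
\]
are the pull-back tensor, the energy density and the energy of \cite{KS1}.

\subsection{Sobolev functions}
We repeatedly use \emph{locality}: if two $W^{1,2}$ functions agree on a measurable set, then their derivatives agree almost everywhere on it.

Let $v_1,\dots,v_m$ be $W^{1,2}$ functions with values in a fixed vector space with a symmetric bilinear form. Approximation by smooth functions gives
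\begin{equation}\label{eq:smooth}
d\la v_i,dv_j\ra=\la dv_i\wedge dv_j\ra
\end{equation}
in the sense of distributions.

A property holds \emph{quasi-everywhere} if it holds outside a set of zero $2$-capacity.

\begin{proposition}[{\cite[4.7, 4.8]{EG}, \cite[Theorem 9.1.3]{AH}}]\label{prop:cap}
Let $m\geq3$.
\begin{enumerate}
\item For $v\in W^{1,2}(\R^m)$, quasi-every point is a Lebesgue point of $v$.
\item A set of $\sigma$-finite $\mathcal H^{m-2}$-measure has capacity zero.
\item If the Lebesgue values of $v\in W^{1,2}(\R^m)$ vanish quasi-everywhere outside an open set $U$, then $v\in W^{1,2}_0(U)$.
\end{enumerate}
\end{proposition}

\subsection{Harmonic maps}
An equivariant map is \emph{harmonic} if it minimizes the energy among equivariant maps.

\begin{theorem}[{\cite[Theorem 2.4.6]{KS1}, \cite[Section 2.3]{KS2}}]\label{thm:KS}
Equivariant harmonic maps $\widetilde M\to K$ are Lipschitz. If $\kappa=-1$ and $\pi_1(M)$ fixes no point of $\partial K$, then such a map exists.
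\end{theorem}

From now on $f$ is harmonic.

\begin{lemma}\label{lem:eq}
Fix a simplex $c$. Put $y=y^c$, $\rho=\rho_c\circ f$ and $P=\pi-\la dy,dy\ra$. Then the equations
\[
\Delta y=-\kappa e\,y,\qquad \Delta\rho^2=2\tr_gP-2\kappa e\rho^2
\]
hold weakly on $U_c$.
\end{lemma}

\begin{proof}
The variations below have small compact support in $U_c$ and are extended equivariantly. For small $t$ they are Lipschitz and keep each $f(x)$ in its open simplex. Their energy densities are thus given almost everywhere by the usual formulas in that simplex.

Let $\kappa=0$. The variation $f+t\psi$, where $\psi$ is a smooth function with values parallel to $V_c$, gives $\Delta y=0$. The variation $f+t\chi(f-y)$, where $\chi$ is a smooth scalar function, gives
\[
\int 2\chi\tr_gP+\la d\chi,d\rho^2\ra=0 .
\]

Let $\kappa=-1$. Rescale $f+t\psi$, with $\psi$ valued in $V_c$, to lie on the hyperboloid. The variation field is $\psi+\la f,\psi\ra f$. Since $\la df,f\ra=0$, we get $\int\la dy,d\psi\ra+e\la y,\psi\ra=0$, that is, $\Delta y=ey$. The second equation follows from $\rho^2=-1-\la y,y\ra$.
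\end{proof}

Since $e$ is bounded, $y^c\in W^{2,2}_\loc(U_c)$. In local coordinates we may therefore define, almost everywhere,
\[
f_i=\partial_iy^c,\qquad f_{ij}=\partial_i\partial_jy^c\qquad\text{on }A_c .
\]
We write $df_j=\sum_kf_{jk}\,dx^k$. Define $\nabla df$ by
\begin{equation}\label{eq:hess}
f_{ij}=(\nabla df)_{ij}+\sum_k\Gamma_{ij}^kf_k-\kappa\,\pi_{ij}f .
\end{equation}
It is trace free by Lemma \ref{lem:eq}, and its values are tangent to $c$. Indeed, for $\kappa=-1$, locality applied twice to $\la y^c,y^c\ra=-1$ gives $\la f_{ij},f\ra=-\pi_{ij}$ on $A_c$.

\subsection{Fibrations of K\"ahler manifolds}
Let $(X,\omega)$ be a compact K\"ahler manifold of complex dimension $n\geq2$. A fibration $\varphi\colon X\to C$ with general fiber $D$ gives an exact sequence
\begin{equation}\label{eq:ses}
\pi_1(D)\longrightarrow\pi_1(X)\overset{\varphi_*}{\longrightarrow}\pi_1^{\orb}(C)\longrightarrow1;
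\end{equation}
see \cite{CKO,Py}. The next lemma is proved by Totaro's argument \cite{Tot}.

\begin{lemma}\label{lem:div}
If $X$ contains uncountably many pairwise disjoint irreducible compact complex hypersurfaces, then one of them is a general fiber of a fibration.
\end{lemma}

\begin{proof}
We may assume that they all have the same class in $H^2(X,\Z)$. It suffices to find a fibration $\varphi$ contracting one of them. Indeed, $D$ is contracted if and only if $\int_D\varphi^*\omega_C\wedge\omega^{n-2}=0$, so then all of them are contracted, and only finitely many lie in singular fibers.

Fix two of them, $D_0$ and $D_1$, and a resolution $\widehat D_0$ of $D_0$. Suppose that $\Alb\widehat D_0\to\Alb X$ is onto. Then $\Pic^0X\to\Pic^0\widehat D_0$ has finite kernel. This kernel contains $\mathcal O(D-D_1)$ for every $D\neq D_0$ in the family. So two members are linearly equivalent. They define a map to $\mathbb P^1$, and we take its Stein factorization.

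Otherwise, the map from $X$ to the cokernel of $\Alb\widehat D_0\to\Alb X$ is nonconstant and contracts $D_0$. Let $\eta$ be the pull-back of a K\"ahler form on this torus. For the pairing $\int a\wedge b\wedge\omega^{n-2}$, the class $[D_0]$ is nonzero, isotropic and orthogonal to $[\eta]$. The Hodge index theorem gives $\int\eta^2\wedge\omega^{n-2}\leq0$. Thus the image of $X$ is a curve, and we again take the Stein factorization.
\end{proof}

We shall produce hypersurfaces from the following two theorems.

\begin{theorem}[{Simpson \cite{Sim}; see \cite{Del,Py} for the K\"ahler case}]\label{thm:Sim}
Let $\alpha\neq0$ be a holomorphic $1$-form on $X$, with primitive $h\colon\widetilde X\to\C$. Then either $\alpha$ is pulled back from the base of a fibration, or all fibers of $h$ are connected.
\end{theorem}

\begin{theorem}[Harvey--Shiffman \cite{HS}]\label{thm:HS}
Let $T$ be a closed integer rectifiable current of bidimension $(k,k)$ on a complex manifold. If its support has zero $\mathcal H^{2k+1}$-measure, then $T$ is a locally finite integral combination of irreducible analytic subsets of dimension $k$.
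\end{theorem}

\section{Proof of Theorem \ref{thm:main}}\label{pf}

In Steps 1 and 2, $M$ is any closed Riemannian manifold of dimension $m\geq3$, and $f\colon\widetilde M\to K$ is an equivariant harmonic map to a $\kappa$-complex.

\subsection{Step 1}
Lemma \ref{lem:eq} gives no control of $f_{ij}$ near the boundary of $U_c$. We obtain this control from the convexity of the energy.

\begin{proposition}\label{prop:W}
In every chart, $\pi_{ij}\in W^{1,2}_\loc$ and $|f_{ij}|\in L^2_\loc$.
\end{proposition}

\begin{proof}
Let $B$ be a small coordinate ball. Choose a smooth vector field on $M$ which equals $\partial_k$ near $\overline B$, and lift its flow to a flow $\tau_t$ on $\widetilde M$. Put $f^t=f\circ\tau_t$. The number $E(f^t)$ is the energy of $f$ for the metric $\tau_{-t}^*g$, so it is smooth in $t$. It is minimal at $t=0$. Hence $E(f^t)\leq E(f)+Ct^2$.

Let $\mu^t(x)$ be the midpoint of $f(x)$ and $f^t(x)$. The map $\mu^t$ is equivariant and Lipschitz. Convexity of the distance gives
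\[
|d\mu^t(v)|\leq\tfrac12\bigl(|df(v)|+|df^t(v)|\bigr).
\]
Put $\delta_t=\frac12e(f)+\frac12e(f^t)-e(\mu^t)$. Since $E(\mu^t)\geq E(f)$,
\begin{equation}\label{eq:defect}
\delta_t\geq0,\qquad\int_M\delta_t\leq Ct^2 .
\end{equation}

More precisely, $\delta_t$ is at least $m/4$ times the average of $(|df(v)|-|df^t(v)|)^2$ over unit vectors $v$. As $df$ is bounded, this gives $|\pi-\tau_t^*\pi|^2\leq C\delta_t$. The difference quotients of $\pi_{ij}$ in the direction $\partial_k$ are therefore bounded in $L^2(B)$. This proves the first assertion.

Next fix $c$, and consider the set $B_t=B\cap A_c\cap\tau_t^{-1}(A_c)$. On it, $\mu^t$ is the midpoint taken inside $c$. By locality, $d\mu^t$ is given there almost everywhere by the chain rule. Identify tangent spaces by parallel transport along a segment of length $\ell$ in $c$. The differential of the midpoint map then sends $(a,b)$ to $(a+b)/2$, except that for $\kappa=-1$ the normal component is also divided by $\cosh(\ell/2)$. Thus
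\[
\delta_t\geq\tfrac14|df-\Pi\,df^t|^2\quad\text{on }B_t,
\]
where $\Pi$ is parallel transport. We have $\ell\leq C|t|$, so $\Pi$ moves unit vectors by $O(|t|)$ in $V_c$. Therefore
\[
\sum_i\left|\frac{\partial_iy^c\circ\tau_t-\partial_iy^c}{t}\right|^2\leq C\left(\frac{\delta_t}{t^2}+1\right)\quad\text{on }B_t,
\]
with $C$ independent of $c$.

As $t\to0$, the measure of $(B\cap A_c)\setminus B_t$ tends to zero. The difference quotients tend to $\partial_k\partial_iy^c$ in $L^2_\loc(U_c)$. Fatou's lemma gives
\[
\int_{B\cap A_c}\sum_i|f_{ik}|^2\leq C\liminf_{t\to0}\int_{B\cap A_c}\left(\frac{\delta_t}{t^2}+1\right).
\]
Sum over $c$ and apply \eqref{eq:defect}.
\end{proof}

By locality, we now have
\begin{equation}\label{eq:dpi}
\partial_k\pi_{ij}=\la f_{ik},f_j\ra+\la f_i,f_{jk}\ra .
\end{equation}

\subsection{Step 2}
The next proposition is the Gauss equation. It says that \eqref{eq:smooth} remains true for the $f_i$, although they do not take values in a fixed vector space.

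\begin{proposition}\label{prop:Gauss}
In every chart, and for all $i,j$,
\begin{equation}\label{eq:Gauss}
d\la f_i,df_j\ra=\la df_i\wedge df_j\ra
\end{equation}
in the sense of distributions.
\end{proposition}

We need some notation and two lemmas. Fix a simplex $c$ and a coordinate ball $\Omega$ whose closure lies in $U_c$ and in the chart. Let $y,\rho,P$ be as in Lemma \ref{lem:eq}, and put
\[
Z=\Omega\cap A_c=\{x\in\Omega\mid\rho(x)=0\}.
\]

For a simplex $d\supset c$, the function $w^d=y^d-y$ lies in $W^{2,2}_\loc(U_d)$. It takes values in the orthogonal complement of $V_c$ in $V_d$, which is Euclidean. On $A_d$ put $w_i=\partial_iw^d$ and $w_{ij}=\partial_i\partial_jw^d$. This defines $w_i$ and $w_{ij}$ almost everywhere on $\Omega$, and both vanish on $Z$. We have orthogonal decompositions
\begin{equation}\label{eq:split}
f_i=\partial_iy+w_i,\qquad f_{ij}=\partial_i\partial_jy+w_{ij}.
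\end{equation}
In particular $P_{ij}=\la w_i,w_j\ra$. By Proposition \ref{prop:W},
\[
P\in W^{1,2}(\Omega)\cap L^\infty(\Omega),\qquad H:=\Bigl(\sum_{i,j}|w_{ij}|^2\Bigr)^{1/2}\in L^2(\Omega).
\]

Regard $P$ as a positive semidefinite matrix, with ordinary trace $\tr P$ and second largest eigenvalue $\lambda_2(P)$. Define
\[
\sigma=\sqrt{\lambda_2(P)},\qquad u=\frac{P}{\sqrt{\tr P}},
\]
with $u=0$ where $P=0$. Let $u_1,\dots,u_m\in\R^m$ be the columns of $u$.

\begin{lemma}\label{lem:rank}
The functions $u$ and $\sigma$ belong to $W^{1,2}(\Omega)$. Almost everywhere,
\[
|du|+|d\sigma|\leq CH,\qquad\bigl|\la w_i,dw_j\ra-\la u_i,du_j\ra\bigr|\leq C\sigma H .
\]
\end{lemma}

\begin{proof}
On $A_d$ we have $P=D^{\mathsf T}D$, where $D\in W^{1,2}_\loc(U_d)$ is the matrix with columns $D_i=\partial_iw^d$.

For $s>0$, the expressions $P/\sqrt{s+\tr P}$ and $\sqrt{s+\lambda_2(P)}$ are locally Lipschitz in $P$. So they lie in $W^{1,2}(\Omega)$. As functions of $D$ they are Lipschitz uniformly in $s$. For the second one, this holds because singular values are $1$-Lipschitz. By locality on each $A_d$, their derivatives are bounded by $CH$. Letting $s\to0$ proves that $u,\sigma\in W^{1,2}(\Omega)$ and gives the first inequality.

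Put $\mathcal U(D)=D^{\mathsf T}D/|D|$. For $D\neq0$, define a linear form $\mathcal B(D)$ on matrices by
\[
\mathcal B(D)[\dot D]=\la D_i,\dot D_j\ra-\bigl\la\mathcal U(D)_i,(d\mathcal U_D[\dot D])_j\bigr\ra ,
\]
and put $\mathcal B(0)=0$. By locality and the chain rule, the form to be estimated equals $\mathcal B(D)[dD]$ almost everywhere on $A_d$. The function $\mathcal B$ is smooth away from $0$ and homogeneous of degree one, so it is Lipschitz.

We claim that $\mathcal B(D)=0$ when $D$ has rank one. Write $D_k=v_k\nu$ for all $k$, where $\nu$ is a unit vector and $v\in\R^m\setminus\{0\}$. Given any $\dot D$, put $\dot v_k=\la\nu,\dot D_k\ra$. The first variation of $D^{\mathsf T}D$ is $v\dot v^{\mathsf T}+\dot vv^{\mathsf T}$, which is also the first variation of $vv^{\mathsf T}$. Now $\mathcal U$ depends only on $D^{\mathsf T}D$. With $\hat v=v/|v|$, we thus have
\[
\mathcal U(D)_i=v_i\hat v,\qquad(d\mathcal U_D[\dot D])_j=\dot v_j\hat v+v_j\dot{\hat v}.
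\]
Since $\la\hat v,\dot{\hat v}\ra=0$, their product is $v_i\dot v_j=\la D_i,\dot D_j\ra$. This proves the claim.

The distance from $D$ to the matrices of rank at most one is at most $\sqrt m$ times its second singular value. Hence $|\mathcal B(D)|\leq C\sigma$ on $A_d$.
\end{proof}

\begin{lemma}\label{lem:qe}
The Lebesgue values of $\sigma$ vanish quasi-everywhere on $Z$.
\end{lemma}

\begin{proof}
The right side of the equation for $\rho^2$ in Lemma \ref{lem:eq} lies in $W^{1,2}$. So $\rho^2\in W^{3,2}_\loc$, and the matrix $S=\frac12(\partial_i\partial_j\rho^2)$ lies in $W^{1,2}_\loc$. By Proposition \ref{prop:cap}(1), it suffices to consider points $x\in Z$ which are Lebesgue points of both $P$ and $S$. At such a point the Lebesgue value of $\sigma$ is $\sqrt{\lambda_2(P(x))}$.

The functions $\rho_r(z)=\rho(x+rz)/r$ are uniformly Lipschitz and vanish at $0$. Let $\rho_0$ be a locally uniform limit along a sequence $r\to0$. Then $\rho_0^2$ has constant Hessian $2S(x)$, is nonnegative and vanishes at $0$. So $\rho_0(z)^2=S(x)(z,z)$. The limit is independent of the sequence, and therefore
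\begin{equation}\label{eq:Taylor}
\rho(x+z)=\sqrt{S(x)(z,z)}+o(|z|).
\end{equation}

We next show that $S(x)=P(x)$. On $A_d$ we have $\rho=|w^d|$. Hence $|\partial_v\rho|\leq\sqrt{P(v,v)}$ almost everywhere, for each $v\in\R^m$. Since $P(x+rz)\to P(x)$ in $L^1_\loc$, the limit satisfies $|\partial_v\rho_0|\leq\sqrt{P(x)(v,v)}$. It follows that $\rho_0(v)^2\leq P(x)(v,v)$, so $S(x)\leq P(x)$. On the other hand, Lemma \ref{lem:eq} gives $\tr_gS-\tr_gP=O(\rho)$ almost everywhere. The two traces thus agree at $x$, which forces $S(x)=P(x)$.

Let $Z'$ be the set of those $x$ for which $P(x)$ has rank at least two. By \eqref{eq:Taylor}, every limiting direction of $Z$ at a point $x\in Z'$ lies in $\ker P(x)$, which has dimension at most $m-2$. Hence there are an $(m-2)$-plane $L$, taken from a fixed countable dense family, and an integer $l\geq1$, such that
\[
|x'-x|\leq2\,|\mathrm{pr}_L(x'-x)|\qquad\text{for all }x'\in Z\text{ with }|x'-x|<1/l .
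\]
Group the points of $Z'$ according to $(L,l)$, and cut each group into finitely many pieces of diameter less than $1/l$. Each piece is bi-Lipschitz to a bounded subset of $\R^{m-2}$. By Proposition \ref{prop:cap}(2), $Z'$ has capacity zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Gauss}]
We prove \eqref{eq:Gauss} on each $U_c$, by downward induction on $\dim c$. Keep the notation above. The open set $\Omega\setminus Z$, which may be empty, is covered by the sets $U_d$ with $d\supsetneq c$. So \eqref{eq:Gauss} holds on it. Put
\[
\beta=\la w_i,dw_j\ra-\la u_i,du_j\ra,\qquad b=\la dw_i\wedge dw_j\ra-\la du_i\wedge du_j\ra .
\]
Then $\beta\in L^2(\Omega)$ and $b\in L^1(\Omega)$. Apply \eqref{eq:smooth} to the $\partial_ky$ and to the $u_k$. In view of \eqref{eq:split}, this shows that \eqref{eq:Gauss} is equivalent to $d\beta=b$ on any open subset of $\Omega$. We must extend this equation across $Z$.

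Let $\psi$ be a smooth $(m-2)$-form with compact support in $\Omega$. Put $\eta_s=\min(\sigma/s,1)$. By Lemma \ref{lem:qe} and Proposition \ref{prop:cap}(3), the coefficients of $\eta_s\psi$ belong to $W^{1,2}_0(\Omega\setminus Z)$. They are also bounded. So they are limits, in $W^{1,2}$ and almost everywhere, of uniformly bounded test functions on $\Omega\setminus Z$. We may therefore test $d\beta=b$ against $\eta_s\psi$:
\[
\int\eta_s\,b\wedge\psi=\int\eta_s\,\beta\wedge d\psi+\int\beta\wedge d\eta_s\wedge\psi .
\]
By Lemma \ref{lem:rank}, the absolute value of the last integral is at most
\[
C\int_{\{0<\sigma<s\}}\sigma H\cdot\frac Hs\leq C\int_{\{0<\sigma<s\}}H^2,
\]
which tends to zero with $s$. The same lemma shows that $\beta=0$ almost everywhere on $\{\sigma=0\}$. Letting $s\to0$ gives
\[
d\beta=\mathbf 1_{\{\sigma>0\}}\,b\qquad\text{on }\Omega .
\]
Outside $Z$ the right side equals $b$ almost everywhere, because $d\beta=b$ there. On $Z$ we have $u=0$ and $w_{ij}=0$, so $b=0$ almost everywhere by locality. Hence $d\beta=b$ on $\Omega$.
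\end{proof}

\subsection{Step 3}
Now let the domain be a compact K\"ahler manifold $(X,\omega)$ of complex dimension $n\geq2$. Extend $\la\ ,\ \ra$ complex bilinearly. In holomorphic coordinates put
\[
Q=\sum\pi_{ab}\,dz^adz^b,\qquad\varepsilon=i\sum\pi_{a\bar b}\,dz^a\wedge d\bar z^b,\qquad\phi=i\sum(\nabla df)_{a\bar b}\,dz^a\wedge d\bar z^b .
\]
The form $\varepsilon$ is semipositive. Its rank is the complex rank of $\partial f$.

\begin{theorem}\label{thm:SS}
Let $f\colon\widetilde X\to K$ be an equivariant harmonic map to a $\kappa$-complex. Then $\phi=0$ almost everywhere, $Q$ is holomorphic on $X$, and $\varepsilon$ is a closed current on $X$. If $\kappa=-1$, then $\ker df$ contains a complex hyperplane at almost every point.
\end{theorem}

\begin{proof}
The $3$-form
\[
\Theta=\la\db f\wedge\partial\db f\ra=\sum_{a,b}d\bar z^a\wedge\la f_{\bar a},df_{\bar b}\ra\wedge d\bar z^b
\]
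is independent of the holomorphic coordinates and descends to an $L^2$ form on $X$. Proposition \ref{prop:Gauss} gives $d\Theta=\la\partial\db f\wedge\partial\db f\ra$. The mixed Christoffel symbols of a K\"ahler metric vanish, so \eqref{eq:hess} reads
\[
i\partial\db f=\phi-\kappa\,\varepsilon f .
\]
For $\kappa=-1$ we have $\la\phi,f\ra=0$ and $\la f,f\ra=-1$. In both cases, testing $d\Theta$ against the closed form $\omega^{n-2}$ yields
\[
\int_X\bigl(\la\phi\wedge\phi\ra+\kappa\,\varepsilon\wedge\varepsilon\bigr)\wedge\omega^{n-2}=0 .
\]

The form $\phi$ is real and trace free, with values in a positive definite space. Hence $\la\phi\wedge\phi\ra\wedge\omega^{n-2}$ is a negative constant times $|\phi|^2\omega^n$. The form $\varepsilon\wedge\varepsilon\wedge\omega^{n-2}$ is nonnegative, and vanishes only where $\varepsilon$ has rank at most one. Thus $\phi=0$. For $\kappa=-1$ it also follows that $\partial f$ has rank at most one, which is the last assertion.

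Finally, $\phi=0$ means that every $f_{a\bar b}$ is orthogonal to the image of $df$. By \eqref{eq:dpi}, $\db Q=0$ and $d\varepsilon=0$ as distributions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By the classification of actions on Gromov hyperbolic spaces \cite[Section 8]{Gro}, $G$ contains a free group of rank two whose nontrivial elements are all loxodromic. Consequently:
\begin{equation}\label{eq:star}
\text{if $G'\subset G$ has finite index, then $[G',G']$ fixes no point of $K$.}
\end{equation}
If $X$ is a curve, it has genus at least two by \eqref{eq:star}, and we take $\varphi=\mathrm{id}$. So assume that $n\geq2$.

Replace $K$ by its barycentric subdivision, and label each new vertex by the dimension of its original simplex. The labels define a $G$-invariant Lipschitz map $p$ from $K$ to a standard simplex in $\R^{\dim K+1}$. This map embeds each simplex smoothly and has discrete fibers.

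Let $f\colon\widetilde X\to K$ be the harmonic map given by Theorem \ref{thm:KS}. It is nonconstant, so $p\circ f$ descends to a nonconstant Lipschitz map
\[
F\colon X\longrightarrow\R^{\dim K+1}.
\]
We claim that there are uncountably many irreducible compact complex hypersurfaces on which $F$ is constant, with pairwise distinct values.

\medskip
\noindent\emph{Case A: $Q=0$.} Where $df$ has real rank one, $Q$ is nonzero. So by Theorem \ref{thm:SS}, at almost every point either $dF=0$ or $\ker dF$ is a complex hyperplane. Choose two components of $F$ which form a map $F'\colon X\to\R^2$ of rank two on a set of positive measure.

Apply the coarea formula to $F'$. For almost every $z$, the fiber $F'^{-1}(z)$ has finite $\mathcal H^{2n-2}$-measure. Moreover, at $\mathcal H^{2n-2}$-almost every point of this fiber, $F$ is differentiable and $\ker dF'=\ker dF$ is a complex hyperplane. The fiber has positive $\mathcal H^{2n-2}$-measure for a set of $z$ of positive measure.

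For almost every such $z$, the slice of the current $[X]$ by $F'$ at $z$ is a nonzero closed integer rectifiable current. It is supported in the fiber and has tangent planes $\ker dF'$ \cite[4.3]{Fed}. By Theorem \ref{thm:HS}, the fiber contains an irreducible compact complex hypersurface $D_z$. The derivative of $F$ along the regular part of $D_z$ vanishes almost everywhere. So $F$ is constant on $D_z$, and the claim holds.

\medskip
\noindent\emph{Case B: $Q\neq0$.} By Theorem \ref{thm:SS}, $Q$ is holomorphic and has rank at most one at every point. The set $\{\xi\in T^*X\mid\xi^2=Q\}$ is thus a compact analytic set, finite and surjective over $X$. Let $X'$ be a K\"ahler resolution of a component that dominates $X$, and let $q\colon X'\to X$ be the projection. The tautological holomorphic form $\alpha$ on $X'$ satisfies $\alpha^2=q^*Q$. Since $q$ is proper and surjective, the image $G'$ of $\pi_1(X')$ has finite index in $G$.

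Let $h$ be a primitive of $\alpha$ on $\widetilde X'$, and let $f'\colon\widetilde X'\to K$ be induced by $f$. Almost everywhere, $df'$ vanishes on $\ker\alpha$. Near a smooth point of the reduced fiber $h^{-1}(z)$, the function $h-z$ is a power of a holomorphic coordinate. The Lipschitz map $f'$ then depends only on that coordinate. Hence $f'$ is constant on each irreducible component of each fiber of $h$, and so on each connected component.

The commutator subgroup of $\pi_1(X')$ preserves every fiber of $h$. If these fibers were all connected, then $[G',G']$ would fix the image of $f'$, contrary to \eqref{eq:star}. By Theorem \ref{thm:Sim}, $\alpha$ comes from a fibration $X'\to C'$. Then $F\circ q$ descends to a nonconstant continuous map on $C'$, which takes uncountably many values. All but finitely many fibers of $X'\to C'$ map onto irreducible hypersurfaces of $X$. The claim holds in this case too.

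\medskip
The hypersurfaces in the claim are pairwise disjoint. By Lemma \ref{lem:div}, one of them, say $D$, is a general fiber of a fibration $\varphi\colon X\to C$. Since $p$ has discrete fibers, $f$ maps each component of the preimage of $D$ to a point. By \eqref{eq:ses}, the normal subgroup $N=\ker\varphi_*$ preserves such a component. It therefore fixes a point of $K$. Its fixed set is closed, convex and $G$-invariant.

By \eqref{eq:star}, the group $G/N=\pi_1^{\orb}(C)$ is not virtually abelian. So the orbifold $C$ is hyperbolic.
\end{proof}

\subsection{The classification and its consequences}

\begin{proof}[Proof of Theorem \ref{thm:class}]
(ii) $\Rightarrow$ (i): Projective manifolds are K\"ahler.

(i) $\Rightarrow$ (iii): Let $G$ be infinite, acting properly and cocompactly on a $(-1)$-complex $K$. Then $G$ is word hyperbolic. It is not virtually cyclic, because its finite index subgroups have even first Betti number. The action is thus non-elementary. The kernel $N$ provided by Theorem \ref{thm:main} fixes a point, so it is finite. The quotient $G/N=\pi_1^{\orb}(C)$ is a cocompact Fuchsian group.

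(iii) $\Rightarrow$ (ii): By Serre's construction \cite[Chapter 1]{ABCKT}, every finite group acts freely on a simply connected projective manifold. This settles the case of finite $G$.

Otherwise, a finite index subgroup of $G$ is a central extension of a surface group by a finite group $A$. The extension splits on any cover of the surface of degree divisible by $|A|$. Hence $G$ has a torsion-free normal subgroup $G_0$ of finite index. Let $G/G_0$ act freely on a simply connected projective manifold $Y$, and let $G$ act on the disk $\mathbb D$ through its Fuchsian quotient. Then $(\mathbb D\times Y)/G$ is a free finite quotient of $(\mathbb D/G_0)\times Y$. It is a projective manifold with fundamental group $G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:metric}]
The universal cover of such a complex is a $(-1)$-complex. The fundamental group of the manifold would then satisfy Theorem \ref{thm:class}(iii), so its rational cohomology would vanish above degree two. But its cohomology is nonzero in the real dimension of the manifold, which is at least four.
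\end{proof}

\begin{remark}
Theorem \ref{thm:SS} holds for $\kappa=0$, but Theorem \ref{thm:main} does not, as a product of two curves of genus two shows. We do not classify the K\"ahler groups that act geometrically on piecewise Euclidean $\CAT(0)$ complexes. We also leave open whether every K\"ahler group of cohomological dimension two is a surface group. Theorem \ref{thm:class} answers this when the group is polyhedrally $\CAT(-1)$.
\end{remark}

\end{document}
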